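\documentclass[12pt]{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\addtokomafont{section}{\rmfamily}
\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\spin}{\mathfrak{spin}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\slc}{\mathfrak{sl}(2,\C)}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
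\newcommand{\tr}{\operatorname{tr}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\Id}{\mathrm{Id}}

\title{\rmfamily Non-flat compact Hermitian manifolds with vanishing holomorphic sectional curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
In every complex dimension $n\geq7$ we construct compact Hermitian manifolds whose Chern connection has vanishing holomorphic sectional curvature but is not flat. This disproves the zero case of the constant holomorphic sectional curvature conjecture. We also construct, in every dimension $n\geq3$, compact non-Kähler manifolds whose Chern curvature has the Kähler symmetries and whose Chern holonomy is $\U(n)$.
\end{abstract}

\section{Introduction}

The \emph{holomorphic sectional curvature} of a Hermitian manifold $(M,g)$ is the function $H(X)=R(X,\bar X,X,\bar X)/|X|^4$ on nonzero vectors of type $(1,0)$, where $R$ is the curvature of the Chern connection. For a Kähler metric, $H$ determines $R$. In the presence of torsion it only determines a symmetrization of $R$. The following long-standing conjecture, which goes back to the work of Balas and Gauduchon \cite{Bal,BG}, predicts that compactness makes up for this loss.

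\medskip\noindent
\textbf{Conjecture.} {\em A compact Hermitian manifold with constant holomorphic sectional curvature $c$ is Kähler if $c\neq0$, and Chern-flat if $c=0$.}

\medskip
The conjecture holds for surfaces \cite{BG,ADM}. In higher dimension it has been verified for special classes, such as locally conformally Kähler metrics with $c\leq0$ \cite{CCN} and nilmanifolds \cite{LZ}. Very recent work treats metrics with parallel Bismut torsion \cite{CZ,Wan,WZ} and Hermitian connections with parallel torsion \cite{CZ2}. Compact Chern-flat manifolds are quotients of complex Lie groups by a theorem of Boothby \cite{Boo}, so the case $c=0$ would give a complete description of compact manifolds with $H\equiv0$. In this article we show that this case is false.

Our setting resembles that of the classification by Moroianu--Schwahn \cite{MS} of geometries with parallel, skew-symmetric and closed torsion, which builds on Agricola--Ferreira--Friedrich \cite{AFF}. There the torsion is regarded as a bracket on each tangent space, closedness becomes the Jacobi identity, and the flat factors that result are Lie groups with their Cartan--Schouten connections. A similar point of view applies to the Chern connection. Its curvature has no $(2,0)$-part, so it always behaves like a flat connection in holomorphic directions. We say that $(M,g)$ is \emph{of Cartan--Schouten type} if the Chern connection preserves a holomorphic Riemannian metric with respect to which its torsion $T$ is totally skew-symmetric. Section~\ref{sec:jacobi} shows that the curvature then measures exactly the failure of the Jacobi identity.

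\medskip\noindent
\textbf{Theorem A.} (Theorem~\ref{thm:jacobi} below)
{\em A Hermitian manifold of Cartan--Schouten type has $H\equiv0$. If it is compact, then it is Chern-flat if and only if $T$ is a Lie bracket on every tangent space.}

\medskip
Cartan and Schouten \cite{CS}, see also \cite{AF}, found one Riemannian manifold with a flat connection whose skew-symmetric torsion is not a Lie bracket, namely $S^7$. Kobayashi and Yoshino \cite{KY} showed that its complexification has compact quotients. The complex manifolds in our main result are theirs, up to a torus factor. What we add, in Section~\ref{sec:sphere}, is the Hermitian metric and the computation of its curvature.

\medskip\noindent
\textbf{Theorem B.} (Theorem~\ref{thm:main} below)
{\em For every $n\geq7$ there is a compact Hermitian manifold of complex dimension $n$ with $H\equiv0$ whose Chern curvature vanishes nowhere. It is balanced, its canonical bundle is trivial, and all its Chern--Ricci tensors vanish. It is not homotopy equivalent to any compact Chern-flat manifold.}

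\medskip
We do not decide the case $c\neq0$, nor the case $c=0$ in dimensions $3\leq n\leq6$.

In these examples $R(X,\bar Y)Z$ is skew-symmetric in $X$ and $Z$. Metrics for which it is symmetric are called \emph{Kähler-like}. Yang and Zheng \cite{YZ} proved that compact Kähler-like manifolds are balanced, hence Kähler if $n=2$. Their work raised the question whether there are compact examples beyond those built from Kähler and Chern-flat manifolds, cf.~\cite{Zhe}. Besides products, one can take holomorphic principal torus bundles with a holomorphic connection over a Kähler manifold, but these still have reducible holonomy. For the Bismut connection the Kähler-like condition forces the torsion to be parallel \cite{ZZ}, which leads to the classification in \cite{BPT}, see also \cite{MS}. In Section~\ref{sec:kl} we prescribe a Lie bracket as the torsion and solve for the metric. It turns out that the Chern connection has no such rigidity.

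\medskip\noindent
\textbf{Theorem C.} (Theorems~\ref{thm:holonomy} and~\ref{thm:betti} below)
{\em Let $\Gamma\subset\SL(2,\C)$ be a torsion-free cocompact lattice and $N=\Gamma\backslash\SL(2,\C)$.
\begin{enumerate}[\upshape(i)]
\item $N$ carries a non-flat Kähler-like metric if and only if $b_1(\Gamma)>0$.
\item In that case, for every complex torus $\T$ of dimension $n-3\geq0$, the manifold $N\times\T$ carries non-Kähler, Kähler-like metrics with Chern holonomy $\U(n)$.
\end{enumerate}}

Lattices with $b_1(\Gamma)>0$ exist by Millson \cite{Mil}. The same condition governs the deformations of the complex structure of $N$ found by Ghys \cite{Ghy}. To our knowledge, Theorem~C gives the first compact non-Kähler, Kähler-like manifolds with irreducible holonomy.

\section{Preliminaries}

Let $(M,g)$ be a connected Hermitian manifold of complex dimension $n$. We extend $g$ complex bilinearly. On a complex manifold, the letters $X,Y,Z,W$ denote vectors of type $(1,0)$ unless stated otherwise. For local holomorphic vector fields, the Chern connection is given by
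\begin{equation}\label{chern}
\nabla_{\bar Y}Z=0,\qquad g(\nabla_XZ,\bar W)=X\,g(Z,\bar W).
\end{equation}
Its torsion is $T(X,Z)=\nabla_XZ-\nabla_ZX-[X,Z]$. Its curvature is of type $(1,1)$, with $R(X,\bar Y)Z=-\nabla_{\bar Y}\nabla_XZ$. Hence, again for holomorphic fields,
\begin{equation}\label{curv}
R(X,\bar Y,Z,\bar W):=g(R(X,\bar Y)Z,\bar W)=-X\bar Y\,g(Z,\bar W)+g(\nabla_XZ,\overline{\nabla_YW}).
\end{equation}
The complex conjugate of this expression is $R(Y,\bar X,W,\bar Z)$. The \emph{Chern--Ricci tensors} are the traces of $R$ over one barred and one unbarred argument. The metric is \emph{balanced} if its fundamental form satisfies $d\omega^{n-1}=0$, which is equivalent to $\tr T(X,\cdot)=0$ for all $X$.

\begin{lem}\label{lem:halves}
Let $D_XZ:=\nabla_XZ-\frac12T(X,Z)$.
\begin{enumerate}[\upshape(i)]
\item $R(X,\bar Y)Z$ is symmetric in $X,Z$ if and only if $T$ is a holomorphic tensor.
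\item $R(X,\bar Y)Z$ is skew-symmetric in $X,Z$ if and only if $D$ is a holomorphic connection. In this case $H\equiv0$ and $2R(X,\bar Y)Z=-(\nabla_{\bar Y}T)(X,Z)$.
\end{enumerate}
\end{lem}
\begin{proof}
For holomorphic fields, $[X,Z]$ is holomorphic and $2D_XZ=\nabla_XZ+\nabla_ZX+[X,Z]$. Therefore
\begin{align*}
R(X,\bar Y)Z-R(Z,\bar Y)X&=-\nabla_{\bar Y}(T(X,Z)),\\
R(X,\bar Y)Z+R(Z,\bar Y)X&=-2\nabla_{\bar Y}(D_XZ),
\end{align*}
and all claims follow.
\end{proof}

Two classical examples underlie our constructions.

\begin{ex}\label{ex:groups}
For a left-invariant Hermitian metric on a complex Lie group, \eqref{chern} shows that left-invariant fields are parallel. Thus $\nabla$ is the flat Cartan--Schouten $(-)$-connection, and $T=-[\cdot,\cdot]$. Boothby's theorem \cite{Boo} states that the universal cover of every compact Chern-flat manifold is of this form.
\end{ex}

\begin{ex}\label{ex:cayley}
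Denote by $X\cdot Y$ the standard bilinear form on $\R^8$ or $\C^8$. We identify $\Lambda^2\C^8$ with $\so(8,\C)$ by $(X\wedge Y)Z=(X\cdot Z)Y-(Y\cdot Z)X$. The invariant bilinear form $\langle A,B\rangle=-\frac12\tr(AB)$ then satisfies $\langle A,X\wedge Y\rangle=AX\cdot Y$.

Let $\gamma_1,\dots,\gamma_7\in\so(8)$ be the Clifford matrices, so that $\gamma_a\gamma_b+\gamma_b\gamma_a=-2\delta_{ab}$ and $\langle\gamma_a,\gamma_b\rangle=4\delta_{ab}$. There is an orthogonal symmetric decomposition
\[\so(8)=\spin(7)\oplus\m,\qquad\spin(7)=\operatorname{span}\{\gamma_a\gamma_b\,|\,a<b\},\qquad\m=\operatorname{span}\{\gamma_a\}.\]
The group $\Spin(7)$ acts transitively on $S^7$ with stabilizer $\mathrm G_2$. For $x\in S^7$, the vectors $\gamma_ax$ form an orthonormal basis of $x^\perp$. Consequently
\begin{equation}\label{cayley}
\Psi(X,Z,Y,W):=\sum_a(\gamma_aX\cdot Z)(\gamma_aY\cdot W)-\langle X\wedge Z,Y\wedge W\rangle
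\end{equation}
is an element of $\operatorname{Sym}^2\Lambda^2\R^8$ with $\Psi(X,Z,X,Z)=0$, and hence a four-form. This is the Cayley form. The octonionic cross product on $x^\perp$ is
\[X\times Z:=\sum_a(\gamma_aX\cdot Z)\,\gamma_ax,\]
and $(X\times Z)\cdot W=\Psi(X,Z,x,W)$ is a three-form on $x^\perp$. We extend $\Psi$ and $\times$ complex multilinearly.

The components $\gamma'_a=\gamma_a-x\wedge\gamma_ax$ of the $\gamma_a$ in $\Lambda^2x^\perp$ satisfy $\langle\gamma'_a,\gamma'_b\rangle=3\delta_{ab}$. By \eqref{cayley}, the endomorphism of $\Lambda^2x^\perp$ defined by $\Psi$ thus has eigenvalues $2$ and $-1$. In particular, it is invertible.
\end{ex}

\section{Chern flatness and the Jacobi identity}\label{sec:jacobi}

A \emph{holomorphic Riemannian metric} is a holomorphic field of nondegenerate symmetric bilinear forms on $T^{1,0}M$.

\begin{defn}
A Hermitian manifold is \emph{of Cartan--Schouten type} if it carries a holomorphic Riemannian metric $b$ such that $\nabla b=0$ and $\tau:=b(T(\cdot,\cdot),\cdot)$ is a $(3,0)$-form.
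\end{defn}

We write $T_X=T(X,\cdot)$ and $\Jac(X,Y,Z)=\sum_{\mathrm{cyc}}T(T(X,Y),Z)$. Norms of tensors are computed by summing over all indices in a unitary frame.

\begin{thm}\label{thm:jacobi}
A Hermitian manifold of Cartan--Schouten type is balanced, has $H\equiv0$, and its Chern--Ricci tensors vanish. If it is compact, then
\[36\int_M|R|^2=\int_M|\Jac|^2.\]
\end{thm}
\begin{proof}
Each $T_X$ is skew-symmetric with respect to $b$, hence trace-free, so $g$ is balanced. The connection $D$ is torsion-free and preserves $b$. It is therefore given by the Koszul formula for $b$, and is holomorphic. By Lemma~\ref{lem:halves}, $H\equiv0$ and $R(X,\bar Y,Z,\bar W)$ is skew-symmetric in $X,Z$. By conjugation it is also skew-symmetric in $Y,W$. So the Chern--Ricci tensors agree up to sign, and they vanish because $R(X,\bar Y)$ is skew-symmetric with respect to $b$.

Next we compute $\nabla^{1,0}T$ as in the real flat case \cite{CS,AF}. Set $S(X,Y,Z,W):=(D_X\tau)(Y,Z,W)$. The vanishing of the $(2,0)$-curvature of $\nabla=D+\frac12T$ reads
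\[0=b(R^D(X,Y)Z,W)+\tfrac12S(X,Y,Z,W)-\tfrac12S(Y,X,Z,W)+\tfrac14b([T_X,T_Y]Z,W).\]
The first and last terms are symmetric under exchanging $(X,Y)$ with $(Z,W)$, so the same holds for the sum of the middle terms. Taking $Z=X$ gives
\[S(X,Y,X,W)=S(X,W,X,Y)=-S(X,Y,X,W),\]
so $S$ is alternating. The difference $(\nabla_X\tau-D_X\tau)(Y,Z,W)$ is a multiple of the four-form $b(\Jac(X,Y,Z),W)$. Hence $\nabla^{1,0}\tau$ is alternating too, and the $(3,0)$-part of the first Bianchi identity becomes
\begin{equation}\label{nablaT}
3(\nabla_XT)(Y,Z)=-\Jac(X,Y,Z).
\end{equation}

Suppose now that $M$ is compact. Since $d\omega^{n-1}=0$, Stokes' theorem applied to $g(\nabla T,\bar T)\wedge\omega^{n-1}$ expresses $\int|\nabla^{1,0}T|^2-\int|\nabla^{0,1}T|^2$ through the action on $T$ of the endomorphism $\sum_iR(e_i,\bar e_i)$, where $(e_i)$ is a unitary frame. This endomorphism vanishes, so the two integrals are equal. The claim follows from \eqref{nablaT} and Lemma~\ref{lem:halves}(ii).
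\end{proof}

\section{Quotients of the complex seven-sphere}\label{sec:sphere}

We now construct compact manifolds of Cartan--Schouten type on which the Jacobi identity fails. We keep the notation of Example~\ref{ex:cayley} and consider the affine quadric
\[Q:=\{z\in\C^8\,|\,z\cdot z=1\},\qquad T^{1,0}_zQ=\{X\in\C^8\,|\,z\cdot X=0\}.\]
The bilinear form of $\C^8$ restricts to an $\SO(8,\C)$-invariant holomorphic Riemannian metric $b$ on $Q$. Its Levi-Civita connection $D$ is the tangential part of the derivative $\partial$ in $\C^8$.

The subspace $\mathfrak l:=\spin(7)\oplus i\m$ is a real form of $\so(8,\C)$, isomorphic to $\so(7,1)$. Let $L\subset\SO(8,\C)$ be the corresponding connected subgroup. It is closed and has the Cartan decomposition $L=\exp(i\m)\Spin(7)$. The next lemma is known \cite{KY}, and we include its short proof.

\begin{lem}\label{lem:transitive}
The group $L$ acts transitively on $Q$, and the stabilizer of a point of $S^7\subset Q$ is $\mathrm G_2$. Moreover $Q$ is homotopy equivalent to $S^7$.
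\end{lem}
\begin{proof}
Separating real and imaginary parts, we can write any $z\in Q$ as $z=\cosh(r)x+i\sinh(r)y$ with $x,y\in\R^8$ orthonormal and $r\geq0$. Letting $r$ decrease to zero retracts $Q$ onto $S^7$.

There is $\gamma\in\m$ with $\gamma^2=-1$ and $y=\gamma x$. Since $\exp(ir\gamma)=\cosh r+i\sinh(r)\gamma$, we obtain $z=\exp(ir\gamma)x$. As $\Spin(7)$ is transitive on $S^7$, the group $L$ is transitive on $Q$.

Finally, suppose that $\exp(ir\gamma)k$ fixes $x\in S^7$, where $k\in\Spin(7)$ and $\gamma^2=-1$. The imaginary part of $\exp(ir\gamma)kx$ is $\sinh(r)\gamma kx$, so $r=0$ and $k\in\mathrm G_2$.
\end{proof}

Let $\sigma$ be the conjugation of $\so(8,\C)$ with respect to $\mathfrak l$. It is given by $A\mapsto\bar A$ on $\spin(7)\otimes\C$ and by $A\mapsto-\bar A$ on $\m\otimes\C$. Hence
\begin{equation}\label{h}
h(A,B):=2\langle A,\sigma B\rangle=2\langle A,\bar B\rangle-\sum_a\langle A,\gamma_a\rangle\overline{\langle B,\gamma_a\rangle}
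\end{equation}
is an $\Ad(L)$-invariant Hermitian form, of signature $(21,7)$. We pull it back by the injective holomorphic bundle map
\[\vartheta:T^{1,0}Q\to Q\times\so(8,\C),\qquad\vartheta_z(X):=z\wedge X.\]
That is, we set $g(X,\bar Y):=h(\vartheta(X),\vartheta(Y))$. Explicitly,
\begin{equation}\label{metric}
g_z(X,\bar X)=2\bigl(|z|^2|X|^2-|z\cdot\bar X|^2\bigr)-\sum_{a=1}^7|\gamma_az\cdot X|^2.
\end{equation}

\begin{lem}
Formula \eqref{metric} defines an $L$-invariant Hermitian metric on $Q$. At every $x\in S^7$ one has $g_x(X,\bar Y)=X\cdot\bar Y$.
\end{lem}
\begin{proof}
The map $\vartheta$ is $\SO(8,\C)$-equivariant and $h$ is $L$-invariant, so $g$ is $L$-invariant. At $x\in S^7$ the $\gamma_ax$ are a real orthonormal basis of $x^\perp$, whence $g_x(X,\bar X)=2|X|^2-|X|^2=|X|^2$. By Lemma~\ref{lem:transitive}, $g$ is positive definite everywhere.
\end{proof}

\begin{prop}\label{prop:curv}
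At $x\in S^7$, the Chern connection of $g$ and its curvature are given by
\[\nabla_XZ=D_XZ-X\times Z,\qquad R(X,\bar Y,Z,\bar W)=2\,\Psi(X,Z,\bar Y,\bar W).\]
In particular $(Q,g)$ is of Cartan--Schouten type, and its holonomy algebra is $\so(7)$.
\end{prop}
\begin{proof}
Since $h$ is positive definite on the image of $\vartheta_z$, there is an $h$-orthogonal projection $\pr$ onto this image. Let $\pr^\perp:=\Id-\pr$. For holomorphic vector fields $X,Y,Z,W$, the function $\vartheta(Z)$ is holomorphic, and
\[\partial_X(\vartheta(Z))=X\wedge Z+z\wedge\partial_XZ=X\wedge Z+\vartheta(D_XZ).\]
By \eqref{chern} we have $g(\nabla_XZ,\bar W)=h(\partial_X(\vartheta(Z)),\vartheta(W))$, that is,
\begin{equation}\label{gauss1}
\vartheta(\nabla_XZ)=\pr\partial_X(\vartheta(Z))=\vartheta(D_XZ)+\pr(X\wedge Z).
\end{equation}
Likewise $X\bar Yg(Z,\bar W)=h(\partial_X(\vartheta(Z)),\partial_Y(\vartheta(W)))$, so \eqref{curv} gives
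\begin{equation}\label{gauss2}
R(X,\bar Y,Z,\bar W)=-h\bigl(\pr^\perp(X\wedge Z),\pr^\perp(Y\wedge W)\bigr).
\end{equation}

We evaluate these formulas at $x\in S^7$. For tangent vectors $X,Z,W$ we have $\langle X\wedge Z,x\wedge\bar W\rangle=0$. Thus \eqref{h} yields
\[h(X\wedge Z,x\wedge W)=-\sum_a(\gamma_aX\cdot Z)(\gamma_ax\cdot\bar W)=-(X\times Z)\cdot\bar W.\]
This means that $\pr(X\wedge Z)=-\vartheta(X\times Z)$, and \eqref{gauss1} gives the formula for $\nabla$. Moreover,
\begin{align*}
h(X\wedge Z,Y\wedge W)&=2\langle X\wedge Z,\bar Y\wedge\bar W\rangle-(X\times Z)\cdot(\bar Y\times\bar W),\\
h(\pr(X\wedge Z),\pr(Y\wedge W))&=(X\times Z)\cdot(\bar Y\times\bar W).
\end{align*}
By \eqref{gauss2}, the curvature is the second line minus the first. By \eqref{cayley}, this difference equals $2\Psi(X,Z,\bar Y,\bar W)$.

The cross product is defined by a three-form. So at $x$ we have $\nabla b=0$, and $T(X,Z)=-2X\times Z$ is totally skew-symmetric. By $L$-invariance both properties hold on all of $Q$. The holonomy group at $x$ preserves $g_x$ and $b_x$, so it lies in $\mathrm O(7)$. Since $\Psi$ is invertible on $\Lambda^2x^\perp$, the endomorphisms $R(X,\bar Y)$ span $\so(7,\C)$. Hence the holonomy algebra is $\so(7)$.
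\end{proof}

\begin{thm}\label{thm:main}
The group $L$ contains torsion-free cocompact lattices. Let $\Gamma$ be one of them, and let $\T$ be a flat complex torus of dimension $n-7\geq0$. Then $M=(\Gamma\backslash Q)\times\T$ is a compact Hermitian manifold with the following properties.
\begin{enumerate}[\upshape(i)]
\item $H\equiv0$, and the Chern curvature vanishes nowhere.
\item $M$ is balanced, its canonical bundle is trivial, and its Chern--Ricci tensors vanish.
\item $M$ is not homotopy equivalent to a compact Chern-flat manifold.
\end{enumerate}
\end{thm}
\begin{proof}
By Borel \cite{Bor}, every connected semisimple Lie group has a cocompact lattice. As $L$ is linear, Selberg's lemma provides a torsion-free subgroup of finite index. Since $Q=L/\mathrm G_2$ with $\mathrm G_2$ compact, $\Gamma$ acts freely, properly discontinuously and cocompactly on $Q$. It acts by holomorphic isometries, so $M$ is a compact Hermitian manifold.

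By Proposition~\ref{prop:curv} and homogeneity, the curvature of $Q$ is given at every point by a nonzero four-form, in a suitable unitary frame. It therefore vanishes nowhere, while $R(X,\bar X,X,\bar X)$ and all traces of $R$ are zero. The torsion $-2X\times Z$ is trace-free, so the metric is balanced. The group $\SO(8,\C)$ preserves the holomorphic volume form of $b$, which thus descends to $\Gamma\backslash Q$. The flat factor $\T$ does not affect any of these properties. This proves (i) and (ii).

The universal cover of $M$ is homotopy equivalent to $S^7$. By Example~\ref{ex:groups}, the universal cover of a compact Chern-flat manifold is a simply connected Lie group. Such a group is homotopy equivalent to a product of compact simple groups, so it is either contractible or has $\pi_3\neq0$. Neither holds for $S^7$, which proves (iii).
\end{proof}

\begin{rem}
The manifold $\Gamma\backslash Q$ is an $S^7$-bundle over the closed hyperbolic $7$-manifold $\Gamma\backslash L/\Spin(7)$. Its torsion satisfies $b(\Jac(X,Y,Z),W)=12\Psi(X,Y,Z,W)$. Thus the curvature is a multiple of the Jacobiator, and $36|R|^2=|\Jac|^2$, as Theorem~\ref{thm:jacobi} predicts.
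\end{rem}

\section{Kähler-like metrics with full holonomy}\label{sec:kl}

We turn to the first case of Lemma~\ref{lem:halves}. Let $G=\SL(2,\C)$, let $\Gamma\subset G$ be a torsion-free cocompact lattice, and let $N=\Gamma\backslash G$. Let $\T$ be a complex torus of dimension $k\geq0$. The tangent bundle of $M=N\times\T$ is trivialized by the Lie algebra $\fa=\slc\oplus\C^k$ of left-invariant holomorphic vector fields. These fields commute with their conjugates, and they are divergence-free for the Haar measure, which we use for all integrals.

For a smooth field $h$ of Hermitian forms on $M$, not necessarily definite, we consider the linear equation
\begin{equation}\label{codazzi}
X\,h(Z,\bar W)=Z\,h(X,\bar W),\qquad X,Z,W\in\fa.
\end{equation}

\begin{lem}\label{lem:linear}
A Hermitian metric on $M$ is Kähler-like if and only if it satisfies \eqref{codazzi}. Its torsion is then $T=-[\cdot,\cdot]$ on $\fa$.
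\end{lem}
\begin{proof}
By \eqref{chern}, for $X,Z,W\in\fa$ we have
\[g(T(X,Z)+[X,Z],\bar W)=X\,g(Z,\bar W)-Z\,g(X,\bar W).\]
If \eqref{codazzi} holds, then $T=-[\cdot,\cdot]$ is holomorphic, and $g$ is Kähler-like by Lemma~\ref{lem:halves}. Conversely, if $T$ is holomorphic, then $W:=T(X,Z)+[X,Z]$ is a holomorphic vector field, and so belongs to $\fa$ by compactness. Integrating the above identity for this $W$ gives $W=0$.
\end{proof}

We first solve \eqref{codazzi} on $N$. We use two bases of $\slc$. The first is $A,E,F$, with $[A,E]=2E$, $[A,F]=-2F$ and $[E,F]=A$. The second is a basis $X_1,X_2,X_3$ of $\mathfrak{su}(2)$ with $[X_1,X_2]=X_3$ cyclically. The Casimir operator
\[C:=A^2+2A+4FE\]
is a nonzero multiple of $\sum_aX_a^2$. It commutes with left-invariant vector fields and with right translations.

\begin{lem}\label{lem:exists}
If $b_1(\Gamma)>0$, then \eqref{codazzi} has a non-constant solution on $N$.
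\end{lem}
\begin{proof}
We begin by finding a real function $u$ on $N$ with $Cu=0$ and $Eu\neq0$. A nonzero harmonic one-form on the hyperbolic manifold $\Gamma\backslash G/\SU(2)$ lifts to $dv$, where $v$ is a non-constant harmonic function on $G/\SU(2)$. For $\gamma\in\Gamma$, the difference $v\circ\gamma-v$ is constant.

Regard $v$ as a function on $G$, and write $X_a=\frac12(K_a-iJK_a)$ with $K_a$ real. Then $K_av=0$ and $[K_a,JK_a]=0$. So $4\sum_aX_a^2v=-\sum_a(JK_a)^2v$ is a multiple of the hyperbolic Laplacian of $v$, and $Cv=0$. For every real left-invariant field $K$, the function $Kv$ is $\Gamma$-invariant and satisfies $C(Kv)=0$. These functions are not all constant. Otherwise $dv$ would be a nonzero closed left-invariant form, which is impossible since $\slc$ is perfect.

Choose a non-constant one. Its right translates also lie in the kernel of $C$, and the conjugates of $E$ span $\slc$. Hence some right translate $u$ satisfies $Eu\neq0$.

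Now define differential operators $P_Z$, depending linearly on $Z\in\slc$, by
\[P_E:=E^2,\qquad P_A:=E(A+4),\qquad P_F:=-\tfrac14(A+2)(A+4).\]
Using $AE=E(A+2)$, we compute
\[AP_E-EP_A=0,\qquad AP_F-FP_A=-\tfrac14C(A+4),\qquad EP_F-FP_E=-\tfrac14CE.\]
Therefore $(XP_Z-ZP_X)u=0$ for all $X,Z\in\slc$. Set
\[h(Z,\bar W):=P_Z\overline{P_W}\,u.\]
The conjugate operators $\overline{P_W}$ commute with all elements of $\slc$, and $u$ is real. So $h$ is Hermitian and satisfies \eqref{codazzi}.

Suppose that $h(E,\bar E)=(E\bar E)^2u$ is constant. Its integral vanishes, so it is zero. The operator $E\bar E$ is symmetric, which gives $E\bar Eu=0$. Then $\int|Eu|^2=-\int u\,E\bar Eu=0$, a contradiction.
\end{proof}

Let $h$ be a solution on $N$, fix $W\in\slc$, and put $f_a:=h(X_a,\bar W)$. Then $X_af_b=X_bf_a$, and consequently
\begin{equation}\label{div}
\sum_aX_af_a=\sum_{\mathrm{cyc}}[X_1,X_2]f_3=\sum_{\mathrm{cyc}}X_1(X_2f_3-X_3f_2)=0.
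\end{equation}
The next lemma shows that second derivatives of solutions obey no further constraint at a given point. Let $o\in N$ be the class of the identity.

\begin{lem}\label{lem:jet}
If $b_1(\Gamma)>0$, there is a solution $h$ of \eqref{codazzi} on $N$ with
\begin{equation}\label{jet}
X_c\bar X_d\,h(X_a,\bar X_b)(o)=\tfrac12(\delta_{cd}\delta_{ab}+\delta_{cb}\delta_{ad})-\tfrac13\delta_{ca}\delta_{db}.
\end{equation}
\end{lem}
\begin{proof}
By \eqref{codazzi}, \eqref{div} and their conjugates, the tensor $X_c\bar X_dh(X_a,\bar X_b)$ is symmetric and trace-free in $c,a$ and in $d,b$. It thus belongs to the real vector space $\mathcal H$ of Hermitian forms on $\operatorname{Sym}^2_0\slc$. The right-hand side of \eqref{jet} also belongs to $\mathcal H$. As a representation of the real Lie group $G$, the space $\mathcal H$ is irreducible, because its complexification is $\operatorname{Sym}^4\C^2\otimes\overline{\operatorname{Sym}^4\C^2}$.

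For $p\in N$, let $\mathcal H_p\subset\mathcal H$ be the subspace of values at $p$ of this tensor, as $h$ runs through all solutions. Right translation by $s\in G$ acts on $\slc$ by $\Ad_{s^{-1}}$ and preserves \eqref{codazzi}. Hence $\mathcal H_p=s\cdot\mathcal H_{ps}$, and in particular $\mathcal H_o$ is $\Gamma$-invariant. By the Borel density theorem \cite{Bor2}, $\Gamma$ is Zariski dense in the real algebraic group $G$. So $\mathcal H_o$ is either $0$ or $\mathcal H$.

If $\mathcal H_o=0$, then $\mathcal H_p=0$ for all $p$. Every coefficient $f$ of every solution then satisfies $X\bar Xf=0$ for all $X\in\slc$. Integration by parts gives $Xf=\bar Xf=0$, so $f$ is constant. This contradicts Lemma~\ref{lem:exists}.
\end{proof}

To pass to higher dimensions we need some linear algebra. For a subspace $U$ of a Hermitian vector space $V$, let $\gl(U)\subset\gl(V)$ denote the endomorphisms that take values in $U$ and vanish on $U^\perp$.

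\begin{lem}\label{lem:generate}
If $U,U'\subset V$ are not orthogonal, then $\gl(U)$ and $\gl(U')$ generate the Lie algebra $\gl(U+U')$.
\end{lem}
\begin{proof}
The space $U'$ is spanned by vectors not orthogonal to $U$. By induction we may thus assume that $U'=\C(p+q)$, with $0\neq p\in U$ and $0\neq q\in U^\perp$. The generated algebra contains $(p+q)(p+q)^*$ and the orthogonal projection $\Pi$ onto $U$. Decomposing into eigenvectors of $\operatorname{ad}\Pi$, we see that it contains $pq^*$, $qp^*$ and $pp^*+qq^*$, hence also $qq^*$. Brackets of the first two with $\gl(U)$ give the remaining elements.
\end{proof}

\begin{thm}\label{thm:holonomy}
If $b_1(\Gamma)>0$, then $M=N\times\T$ carries non-Kähler, Kähler-like metrics with Chern holonomy $\U(n)$, where $n=3+k$. They can be chosen arbitrarily close to a Chern-flat metric.
\end{thm}
\begin{proof}
Let $h$ be as in Lemma~\ref{lem:jet}. Let $\varphi$ be a smooth real function on $\T$ which equals $\frac14|w|^4$ in linear coordinates $w$ near $0$, and put $h'(Z,\bar W):=Z\bar W\varphi$. Pulled back to $M$, both $h$ and $h'$ satisfy \eqref{codazzi}.

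Choose a constant Hermitian metric $g_0$ on $\fa$. If $k>0$, choose it so that $\slc$ and $\C^k$ are not orthogonal. By Lemma~\ref{lem:linear}, for small $\varepsilon>0$ the metric
\[g_\varepsilon:=g_0+\varepsilon(h+h')\]
is Kähler-like, with torsion $-[\cdot,\cdot]\neq0$. By \eqref{chern} and \eqref{curv}, its curvature satisfies
\[R^\varepsilon(X,\bar Y,Z,\bar W)=-\varepsilon\,X\bar Y(h+h')(Z,\bar W)+O(\varepsilon^2),\qquad X,Y,Z,W\in\fa.\]
Let $\rho(X,\bar Y)\in\gl(\fa)$ be the limit of $-\varepsilon^{-1}R^\varepsilon(X,\bar Y)$ at the point $(o,0)$.

Contracting \eqref{jet} with a matrix $(B_{cd})$ gives the map
\[B\longmapsto\tfrac12(\tr(B)\Id+B^t)-\tfrac13B.\]
Its eigenvalues are $\frac53$, $\frac16$ and $-\frac56$, so it is invertible. Hence the $\rho(X,\bar Y)$ with $X,Y\in\slc$ span $\gl(U)$, where $U$ is the $g_0$-orthogonal complement of $\C^k$. For $h'$, the corresponding map is $B\mapsto\frac12(\tr(B)\Id+B^t)$, which is invertible as well. So the $\rho(X,\bar Y)$ with $X,Y\in\C^k$ span $\gl(U')$, where $U'=\slc^\perp$.

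We have $U+U'=\fa$. If $k>0$, our choice of $g_0$ ensures that $U$ and $U'$ are not orthogonal. By Lemma~\ref{lem:generate}, the $\rho(X,\bar Y)$ generate $\gl(\fa)$. This means that finitely many iterated brackets form a basis, which is an open condition. So for small $\varepsilon>0$ the endomorphisms $R^\varepsilon(X,\bar Y)$ at $(o,0)$ generate $\gl(\fa)$ too. They belong to the complexified holonomy algebra, and the holonomy group is therefore $\U(n)$.
\end{proof}

It remains to show that the condition on $\Gamma$ is necessary. We use the following consequence of the classification of unitary representations of $\SL(2,\C)$ and of Matsushima's formula, see \cite[Ch.~VII]{BW}. There is exactly one nontrivial irreducible unitary representation of $G$ on which $C$ and $\bar C$ both vanish, and its multiplicity in $L^2(\Gamma\backslash G)$ is $b_1(\Gamma)$.

\begin{thm}\label{thm:betti}
If $b_1(\Gamma)=0$, then every Kähler-like metric on $N$ is Chern-flat.
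\end{thm}
\begin{proof}
By Lemma~\ref{lem:linear}, such a metric $g$ satisfies \eqref{codazzi}. Fix $W\in\slc$ and put $f_a=g(X_a,\bar W)$. Then
\[\sum_aX_a^2f_b=\sum_aX_aX_bf_a=\sum_a[X_a,X_b]f_a+X_b\sum_aX_af_a=0,\]
by the symmetry of $X_cf_a$ and by \eqref{div}. Thus $C$ annihilates all coefficients of $g$. Since $g$ is Hermitian, so does $\bar C$.

The space $L^2(\Gamma\backslash G)$ is a Hilbert sum of irreducible representations. By the result just quoted, the only summand annihilated by $C$ and $\bar C$ consists of the constants. So $g$ comes from a left-invariant metric, which is Chern-flat by Example~\ref{ex:groups}.
\end{proof}

\end{document}
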